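\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bd}{\partial}
\newcommand{\rmv}{\smallsetminus}
\newcommand{\Y}{\mathcal{Y}}

\title[Crossing changes between hyperbolic knots]{FINITENESS AND DECIDABILITY OF GENERALIZED CROSSING CHANGES BETWEEN HYPERBOLIC KNOTS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that any two hyperbolic knots in $S^3$ are related by only finitely many non-nugatory generalized crossing changes, and give an algorithm that lists them. In particular, Gordian distance one is decidable for hyperbolic knots, and so is the existence of a cosmetic crossing.
\end{abstract}
\maketitle

\section{Introduction}

Any two knots in $S^3$ are connected by a sequence of crossing changes, and the length of a shortest sequence is their \emph{Gordian distance}. Even distance one is hard to recognize, since a knot has infinitely many diagrams in which to look for the crossing.

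Let $D$ be an embedded disk whose interior meets a knot $K$ twice, with opposite signs. Its boundary $L$ is a \emph{crossing circle}, and $-1/q$ surgery on $L$, for a nonzero integer $q$, is a \emph{generalized crossing change of order $q$}. Orders $\pm1$ give the classical crossing changes. The change is \emph{nugatory} if $L$ bounds a disk disjoint from $K$. Following Ishihara and Rathbun \cite{IR}, we call two changes \emph{equivalent} if they have the same order and an orientation preserving homeomorphism of $S^3$ carries one pair $(K,L)$ to the other.

Crossing changes between prescribed knots are understood in some special families. Torisu \cite{To} and Darcy and Sumners \cite{DS} treat two-bridge knots. Buck, Ishihara, Rathbun and Shimokawa \cite{BIRS} describe the changes between fibered knots of equal genus by arcs in the fiber, and Ishihara and Rathbun \cite{IR} use the Farey graph to list them in genus one, in every ambient manifold. Coward and Lackenby \cite{CL} list the crossing changes that unknot a genus one knot, and raise the questions of finiteness and decidability in higher genus. The closest general result is due to Lackenby \cite{La3}: on a non-satellite knot, the changes that have order $|q|\geq2$ \emph{and} lower the genus are finite in number and can be found algorithmically. In this paper, we remove both restrictions for pairs of hyperbolic knots.

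\begin{thm}\label{thm:main}
Let $K$ and $K'$ be hyperbolic knots in $S^3$. Up to equivalence, only finitely many non-nugatory generalized crossing changes, of all orders together, turn $K$ into $K'$. There is an algorithm that lists them, given diagrams of $K$ and $K'$.
\end{thm}

\begin{cor}\label{cor:gordian}
There is an algorithm that decides whether two hyperbolic knots have Gordian distance one.
\end{cor}

The case $K=K'$ is included. A non-nugatory change that preserves the oriented knot type is called \emph{cosmetic}. It is conjectured that none exist; see \cite{Ka} for fibered knots and \cite{Lee} for knots whose double branched cover is an L-space.

\begin{cor}\label{cor:cosmetic}
A hyperbolic knot has at most finitely many cosmetic generalized crossing changes up to equivalence, and there is an algorithm that decides whether it has any.
\end{cor}

A crossing change takes place along an arc $\alpha$ in a minimal genus Seifert surface for one of the two knots, say $K$ (Lemma \ref{lem:arc}). If $\alpha$ is complicated, then the exterior of $K\cup\alpha$ is obtained from a simple manifold by complicated gluings along subsurfaces. Since $K$ is fixed, some of these gluings must cancel in its exterior, and the same is true of $K'$ (Proposition \ref{prop:wide}). We show that they cannot cancel in both (Lemma \ref{lem:dual}). The hierarchical treatment of subsurfaces is modeled on Masur and Minsky \cite{MM}, and the principle that complicated gluings give complicated manifolds is familiar from work such as \cite{BMNS}. Lemma \ref{lem:dual} adapts a sutured manifold argument of Lackenby \cite{La1}; Taylor \cite{Ta} proves related inequalities for rational tangle replacements.

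\begin{rem}
Our proof does not cover satellite knots or torus knots, and the algorithm is far from practical. Also, the analogous finiteness fails for integral Dehn surgery, where one gluing can cancel in two different fillings \cite{Os}.
\end{rem}

Section \ref{sec:defs} contains definitions and the geometric tools. In Section \ref{sec:wide} we study complicated gluings in a fixed knot exterior, and in Section \ref{sec:changes} we compare the two exteriors. In Section \ref{sec:classes} we prove Theorem \ref{thm:main} and its corollaries. Two background lemmas are proved in the Appendix.

\section{Definitions and Background}\label{sec:defs}

A quantity is \emph{bounded} in terms of some data if it has an upper bound that can be computed from those data. We use standard algorithms \cite{Ku,Ma} to compute JSJ decompositions and hyperbolic structures, to compare hyperbolic links, and to list the finitely many essential surfaces of given Euler characteristic in a hyperbolic knot exterior.

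\subsection{Crossing arcs}

Suppose a change of order $q$ turns $K$ into $K'$, and let $X$ and $X'$ be their exteriors. Let $\alpha\subset X$ be an arc in $D$ joining the two punctures, and let $E$ be its exterior in $X$. On $\bd E$ there are a meridian $b$ of $\alpha$ and meridians $m_1,m_2$ of the two arcs into which the ends of $\alpha$ divide $K$. Cutting $\bd E$ along $m_1\cup m_2$ gives a four-holed sphere $\Pi$, which $b$ divides into pairs of pants $P_1$ and $P_2$.

We may place $L$ on $\Pi$, meeting $b$ twice. Let $b'$ be obtained from $b$ by $|q|$ Dehn twists along $L$, of the appropriate sign. Then $X$ and $X'$ are obtained from $E$ by attaching a $2$-handle along $b$ and $b'$, respectively. The curve $b'$ meets each $P_i$ in $2|q|$ parallel essential arcs. Let $\alpha'\subset X'$ be the cocore of the second handle.

\begin{lem}\label{lem:arc}
If the change is non-nugatory and $g(K')\leq g(K)$, then after an isotopy $D$ meets a minimal genus Seifert surface $S$ for $K$ exactly in $\alpha$, and $\alpha$ is essential in $S$.
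\end{lem}

\begin{proof}
The link $K\cup L$ is not split. By Gabai's theorem \cite{Ga}, as applied in \cite{ST,KL}, the least genus of a Seifert surface for $K$ disjoint from $L$ is $\max\{g(K),g(K')\}$. Such a surface meets $D$ in one arc and some circles. Remove the trivial circles by incompressibility and the others by shrinking $D$. If the arc were inessential, the change would be nugatory.
\end{proof}

In particular, $\alpha$ is not homotopic into $\bd X$. If $K$ is hyperbolic, then a loop in $S$ that is peripheral in $X$ is already peripheral in $S$ \cite{Fe}.

\subsection{Systems of surfaces}

Let $V$ be $E$ or a knot exterior. A \emph{system} in $V$ is a finite set $\Y$ of disjoint, compact, connected, orientable surfaces in the interior of $V$, called its \emph{members}. We require that each member has nonempty boundary, is neither a disk nor a pair of pants, and contains only loops having linking number zero with the knot. A member that is not an annulus is a \emph{plate}.

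The exterior $V_\Y$ is obtained by removing the interior of a neighborhood $N(Y)=Y\times[-1,1]$ of each member. The surfaces $Y\times\{\pm1\}$ are the \emph{sides} of $Y$, and the components of $\bd Y\times[-1,1]$ are its \emph{rims}. If $Y$ is an annulus, then its rims determine the \emph{framing slope} $s$ on the torus $\bd N(Y)$, at distance one from the meridian $\mu$.

Triangulations of $V_\Y$ will contain the rims and a meridian of the knot as subcomplexes, and also $b,m_1,m_2,L$ when $V=E$. The \emph{size} of a triangulation is its number of tetrahedra. To recover $V$ from $V_\Y$ one must know how the two sides of each member are glued. Given a triangulation, we measure this as follows. The \emph{width} of an annulus is the least number of edges in a loop of slope $\mu$. For a plate $Y$, choose on each side an essential, non-peripheral simple closed curve crossing as few edges as possible. The \emph{width} of $Y$ is the distance between these two \emph{reference curves} in the curve graph of $Y$. For a one-holed torus or four-holed sphere we use the Farey graph.

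A member $Y$ is \emph{removable} if $V_\Y$ contains a product $Y\times I$ with one end a side of $Y$ and the other, the \emph{far end}, contained in a side of a different member.

\begin{lem}\label{lem:remove}
Suppose $V_\Y$ has a triangulation of size at most $c$, and $Y$ is removable. Then $V_{\Y\rmv\{Y\}}$ has a triangulation of size bounded in terms of $c$. On the boundary it agrees with the old one, up to a homeomorphism supported in the far end.
\end{lem}

\begin{proof}
Glue $N(Y)$ back by a map of bounded complexity. This differs from the true gluing by a homeomorphism of one side that fixes its boundary, and that homeomorphism extends over the product.
\end{proof}

\subsection{Geometric pieces and area}

Let $V$ be a hyperbolic knot exterior. Call $\Y$ \emph{essential} if $V_\Y$ is irreducible and the sides of the plates are incompressible. In this case, double $V_\Y$ along the sides of the plates. The JSJ decomposition of the double and the geometries of its pieces can be chosen invariant under the reflection. Thus $V_\Y$ is cut along essential annuli and tori into \emph{pieces}. The parts of the boundary of a piece that lie in sides of plates are its \emph{faces}, and the remaining annuli and tori are its \emph{walls}. Each piece $G$ is of one of three kinds.
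\begin{itemize}
\item An \emph{$I$-bundle}, whose faces form its horizontal boundary.
\item A \emph{hyperbolic} piece, which has a metric of finite volume with totally geodesic faces and with cusps at the walls.
\item A \emph{Seifert} piece with vertical faces and walls, whose base orbifold has such a metric.
\end{itemize}
No wall has an $I$-bundle on both sides. A plate is \emph{loose} if one of its sides is, up to collars, a face of an $I$-bundle piece. An annular member is \emph{loose} if its torus lies in a Seifert piece that has fiber $s$ and meets another member.

If a plate is not loose, then each of its sides contains a non-peripheral essential curve lying in a face of a hyperbolic or Seifert piece. Indeed, if some wall meets the side in a non-peripheral curve we take that curve, and otherwise the side is, up to collars, a face of a hyperbolic piece.

A \emph{surface in $G$} is a map $f\colon\Sigma\to G$ of a compact oriented surface, each of whose boundary curves maps to a face, maps to a wall, or is divided into arcs mapping alternately to faces and walls. Its \emph{index} is
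\[ I(\Sigma)=\#\{\text{wall arcs}\}-2\chi(\Sigma). \]
Fix an embedded horospherical section of each cusp. The \emph{length} of a curve or arc in a wall is the least length of a (relative) cycle homologous to its image in the section. On a torus wall of a Seifert piece, this is a fixed multiple of the intersection number with the fiber. The second part of the next lemma is the area argument of Agol \cite{Ag} and Lackenby \cite{La2}.

\begin{lem}\label{lem:area}
Let $f\colon\Sigma\to G$ be a surface in a hyperbolic or Seifert piece, with no component of negative index.
\begin{enumerate}
\item Let $\nu$ be a link in the interior of $G$, consisting of regular fibers if $G$ is Seifert. Then $f$ is homotopic rel $\bd\Sigma$ to a map meeting $\nu$ at most $C\,I(\Sigma)$ times, where $C$ is bounded in terms of $(G,\nu)$.
\item Consider the boundary curves and arcs of $\Sigma$ that map to a wall $W$. Suppose that two of them are joined by a simple arc homotopic into $W$ only if they have the same oriented homology class. Then their total length is at most $4\pi I(\Sigma)$.
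\end{enumerate}
\end{lem}

\begin{proof}
If $G$ is Seifert, we work in the base orbifold and lift homotopies. In a component of index $I\geq1$, collapse each wall arc and wall curve to an ideal vertex. Put one vertex on each face curve, or one in the interior if the component is closed. A triangulation with these vertices has at most $4I$ triangles, so straightening gives area at most $4\pi I$. A component of index zero is a rectangle, annulus or torus, and can be homotoped to have arbitrarily small area. These homotopies keep $\bd\Sigma$ in the faces and walls.

For (1), apply the coarea formula in a fixed neighborhood $\nu\times D^2$. Some parallel copy of $\nu$ is met at most $C\,I(\Sigma)$ times, and an isotopy carries this copy to $\nu$. The track of the homotopy of $\bd\Sigma$ lies in $\bd G$ and adds no intersections.

For (2), take a component of the preimage of the cusp at $W$. Any two of its ideal vertices are joined by a simple arc homotopic into $W$. Hence the sum of their classes has length equal to the sum $\ell$ of their lengths. The level set at depth $t$ in the cusp represents this class, so it has length at least $e^{-t}\ell$. The component therefore has area at least $\ell$.
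\end{proof}

\begin{lem}\label{lem:height}
Let $\nu^\pm$ be curves at distance $d\geq3$ in the curve graph of a plate $Y$. Give $B=Y\times[-1,1]$ the walls $\bd Y\times[-1,1]$ and neighborhoods of $\nu^\pm\times\{\pm1\}$. Then $B$ has the geometry of a hyperbolic piece. Each wall in $\bd Y\times[-1,1]$ has an embedded section in which a spanning arc has length at least $ad-a'$, where $a,a'>0$ are computable from $\chi(Y)$.
\end{lem}

\begin{proof}
The curves fill $Y$, so $B$ is acylindrical and the metric exists by Thurston's theorem. Choose the section of circumference one. It is embedded by Shimizu's lemma. It misses the face planes that do not enter the cusp, because these are disjoint from their translates.

Futer and Schleimer \cite[Theorem 1.2]{FS} prove the following. In a quasi-Fuchsian manifold, the convex core meets the maximal cusp at a puncture $p$ in an annulus whose height is bounded below by an explicit increasing linear function of the arc complex distance between shortest arcs from $p$ to $p$ on the two boundary surfaces of the core. The coefficients depend only on the Euler characteristic.

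Now $B$ is the convex core of a strong limit of quasi-Fuchsian manifolds in which $\nu^\pm$ are pinched \cite{Ab}. Eventually the shortest arcs miss $\nu^+$ and $\nu^-$, respectively, so their distance is at least linear in $d$. The maximal cusp has circumference at most $6|\chi(Y)|$ \cite{Ag,La2}. Finally, the limit sets converge \cite{JM}, and they are connected, so the lower bound on the width of the strip containing them passes to the limit.
\end{proof}

We need two more facts, whose proofs are in the Appendix.

\begin{lem}\label{lem:supply}
Given a hyperbolic knot exterior $V$, one can compute $k$ with the following property. For every homotopically nontrivial loop $\lambda$ in $V$, there is a map $(F,\bd F)\to(V,\bd V)$ of a compact orientable surface with $0\leq-\chi(F)\leq k$ that cannot be homotoped off $\lambda$.
\end{lem}

\begin{lem}\label{lem:sutured}
Let $M$ be a compact, connected, orientable, irreducible $3$-manifold whose boundary consists of at least two tori. Let $b$ be a slope on one of them, $T_0$. Suppose that:
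\begin{enumerate}
\item the Thurston norm of some class in $H_2(M,\bd M\rmv T_0)$ drops in the filling $M(b)$;
\item $M(b)$ is irreducible, and every incompressible torus in $M$ that bounds a solid torus in $M(b)$ is parallel to $T_0$.
\end{enumerate}
Let $Q\subset M$ be a properly embedded surface without disk or sphere components, in which no arc joining two different boundary curves on $T_0$ is homotopic into $T_0$. Then $-\chi(Q)$ is at least the geometric intersection number of $\bd Q$ with $b$.
\end{lem}

\section{Wide Systems}\label{sec:wide}

In this section we show that a fixed knot exterior cannot be assembled by complicated gluings unless some of them can be combined.

\begin{prop}\label{prop:wide}
Let $V$ be a hyperbolic knot exterior. Let $\Y$ be a nonempty essential system in $V$ with no loose member, and triangulate $V_\Y$ with size at most $c$. Then some member has width bounded in terms of $V$ and $c$.
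\end{prop}

\begin{proof}
There are finitely many triangulated exteriors, so fix one. Suppose all the widths are large. Each use of ``large'' below means larger than a number computable from $V$ and $c$.

\smallskip
\noindent\emph{Step 1. Annuli that are fibers.}
Call an annular member \emph{slack} if its torus lies in a Seifert piece with fiber $s$. Such a piece meets no other member. Fill the slack members back in. The fibration of each of these pieces extends, and its Euler number, measured against fixed slopes on the remaining boundary tori, is large.

Suppose a piece becomes a solid torus $U$. The meridian of $U$ is then long and projectively close to the fiber. So if the adjacent piece is Seifert, this meridian has large distance from the fiber of that piece. If the adjacent piece also contained a slack member, extend its fibration over $U$. This changes its Euler number by a bounded amount. If the result is again a solid torus, the same conclusions hold for it and we continue. In the end, the altered pieces form Seifert manifolds with incompressible boundary, and solid tori adjacent to unaltered pieces.

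Let $\Lambda$ consist of the boundary curves of the plates, the cores of the annuli that are not slack, and the cores of these solid tori. Each core of either kind is surrounded by a wall of an unaltered piece, and its meridian has large length there.

If $\Lambda$ is empty, then $V$ is a union of hyperbolic and Seifert manifolds along incompressible tori. So it consists of one hyperbolic piece and copies of $T^2\times I$, each coming from a slack member. Members are null-homologous, so each of these copies is fibered by longitudes, and hence there is just one. The meridian of the knot is a fixed slope on $\bd V$, and the large twist makes it long on the hyperbolic piece. That piece is homeomorphic to $V$, so this is impossible.

Thus $\Lambda$ is nonempty. Its exterior $\Omega$ is a union, along incompressible surfaces, of unaltered pieces, Seifert manifolds, and the products $Y\times[-1,1]$ of the plates, which are glued along their sides only. Hence $\Omega$ is irreducible and has incompressible boundary.

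\smallskip
\noindent\emph{Step 2. An inequality.}
Let $f\colon(Q,\bd Q)\to(\Omega,\bd\Omega)$ be a map of a connected oriented surface with $\chi(Q)\leq0$. Suppose no simple arc joining two different boundary curves is homotopic into $\bd N(\Lambda)$. Let $p$ be the number of boundary curves that are nonzero multiples of meridians of $\Lambda$. Given $\varepsilon>0$, we claim that for large widths
\begin{equation}\label{eq:long}
p\leq\varepsilon\,|\chi(Q)|.
\end{equation}

Arrange that each boundary curve crosses the rims monotonically, or lies in a rim if it is parallel to one. Cut $Q$ along the preimages of the sides of plates and of the walls. The indices of the resulting parts sum to $-2\chi(Q)$. A part of negative index is a disk with at most one wall arc. That arc is not in $\bd Q$, since its ends would lie on different sides. Such disks can therefore be removed by a homotopy, because the sides and walls are essential. So all parts have nonnegative index. Lemma \ref{lem:area}(2) now shows that the number of meridional boundary curves around each core is an arbitrarily small multiple of $|\chi(Q)|$.

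Let $Y$ be a plate. Since it is not loose, its sides contain non-peripheral curves $\nu^\pm$ in faces of hyperbolic or Seifert pieces. They can be chosen from the triangulated exterior alone, so their distance in the curve graph is large. Push them into the interiors of their pieces, apply Lemma \ref{lem:area}(1), and then move them back by an ambient isotopy. After this homotopy, $f$ meets $\nu^+\cup\nu^-$ at most $C|\chi(Q)|$ times, with $C$ bounded.

Remove the circles in the preimage of the sides of $Y$ that bound disks in $Q$. This creates no intersections with $\nu^\pm$. The preimage of $Y\times[-1,1]$ is now a surface in the manifold $B$ of Lemma \ref{lem:height}. It has no component of negative index, and its index is at most $(C+2)|\chi(Q)|$. Each meridional boundary curve around $\bd Y$ contributes at least one spanning arc in $\bd Y\times[-1,1]$, and arcs from the same curve have the same orientation. Lemmas \ref{lem:area}(2) and \ref{lem:height} show that the number of these arcs is an arbitrarily small multiple of $|\chi(Q)|$. Since $\Lambda$ has boundedly many components, \eqref{eq:long} follows.

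\smallskip
\noindent\emph{Step 3. The contradiction.}
Take $k$ from Lemma \ref{lem:supply} and $\varepsilon<1/(k+1)$. Let $\lambda$ be a component of $\Lambda$. If $\lambda$ is homotopically nontrivial in $V$, let $F$ be a surface that cannot be homotoped off it. Otherwise, let $F$ be a singular disk bounded by a curve on $\bd N(\lambda)$ that is not a multiple of the meridian. Removing $p$ disks that map into $N(\Lambda)$ leaves a surface $Q$ in $\Omega$, whose new boundary curves are nonzero multiples of meridians. Minimize $p$ over the homotopy class of $F$, or over all such disks.

If a simple arc joining two different boundary curves of $Q$ were homotopic into $\bd N(\Lambda)$, then cutting along it would lower $p$. So if $p\geq1$, then \eqref{eq:long} gives $p\leq\varepsilon(k+p)$, which is false. Thus $p=0$. This contradicts either the choice of $F$ or the incompressibility of $\bd\Omega$.
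\end{proof}

\section{Crossing Changes}\label{sec:changes}

In this section $K$ and $K'$ are hyperbolic, and $\alpha\subset S$ is as in Lemma \ref{lem:arc}. We first describe the systems we will use. We then find a cancellation in $X$, and show that it prevents any cancellation in $X'$.

\subsection{Level systems}

Let $S_t$, $t\in[-1,1]$, be parallel copies of $S$, with $\alpha\subset S_0$. A \emph{level system} is a system whose members are $\pi_1$-injective subsurfaces of distinct surfaces $S_t$ with $t\neq0$. These surfaces and $S_0$ are the \emph{marked levels}. A level system lies in each of $E$, $X$ and $X'$. A triangulation of $E_\Y$ gives triangulations of $X_\Y$ and $X'_\Y$ with the same widths, and with size bounded in terms of its own size and $q$. The members are $\pi_1$-injective in $X$, so $\Y$ is essential in $X$.

\begin{lem}\label{lem:level}
Let $\Y$ be a level system.
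\begin{enumerate}
\item An incompressible annulus in $X_\Y$ that joins an annular member $Y$ to another member has the framing slope on $\bd N(Y)$.
\item Let $R\subset X$ be an $I$-bundle over a surface of negative Euler characteristic. Suppose its horizontal boundary is a $\pi_1$-injective subsurface of the sides of plates, and its vertical boundary lies in $X_\Y$. (Other members may lie inside $R$.) Then $R$ is a product. Its vertical annuli can be rechosen, still in $X_\Y$, so that the marked levels meet $R$ in horizontal surfaces. These surfaces and the two ends are then all co-oriented in the same direction.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise the annulus meets the level of $Y$ in arcs, all of whose ends are on $\bd N(Y)$. An outermost arc gives a loop in that level which crosses the core of $Y$ once and is null-homotopic in $X$. But $S$ is incompressible.

(2) Remove trivial circles of intersection between the marked levels and the vertical annuli. The levels then meet $R$ in horizontal surfaces and in annuli parallel to the vertical boundary. Remove the annuli by shrinking $R$ past them.

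Suppose $R$ is twisted, or two consecutive horizontal surfaces have opposite co-orientations. Then $R$ contains a smaller $I$-bundle whose interior misses some $S_t$ and whose whole horizontal boundary lies on one side of $S_t$. Replace this part of $S_t$ by the vertical annuli of the smaller bundle, and discard closed components. The result is a Seifert surface of smaller genus, a contradiction.
\end{proof}

\begin{lem}\label{lem:blocked}
With $R$ in the position of Lemma \ref{lem:level}(2), let $A$ be a vertical annulus whose core is not peripheral in $X$. If some curve of $A\cap S_0$ cannot be isotoped off $\alpha$ in $S_0$, then the two ends of $A$ are not freely homotopic in $E$.
\end{lem}

\begin{proof}
Pass to the cover of $X$ corresponding to the maximal cyclic subgroup containing the core of $A$. Since $X$ is hyperbolic, each end of $A$ has a unique compact lift. The given curve lifts to the core of a component $\widetilde S$ of the preimage of $S_0$, and $\widetilde S$ separates the cover. The lift of $A$ crosses $\widetilde S$ always in the same direction, so $\widetilde S$ separates its ends. Any homotopy between the ends therefore meets $\widetilde S$ in a nonzero power of its core, and hence meets $\alpha$.
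\end{proof}

\begin{lem}\label{lem:inE}
Let $Y$ be a member of a level system. Suppose $E_\Y$ contains either an incompressible annulus joining the annulus $Y$ to another member, or an $I$-bundle as in Lemma \ref{lem:level}(2) whose horizontal boundary includes a side of the plate $Y$. Then $Y$ is removable in $E$.
\end{lem}

\begin{proof}
The first case follows from Lemma \ref{lem:level}(1). In the second, the bundle $R$ is a product, and we need only exclude that its far end lies on $Y$. If it does, then $R\cup N(Y)$ is a surface bundle over the circle. By the co-orientations, a boundary torus of this bundle carries a loop of nonzero linking number with $K$, as well as a curve of $\bd Y$. So the torus is $\pi_1$-injective in $X$, and hence parallel to $\bd X$. As it misses $\alpha$, the arc $\alpha$ lies in a collar of $\bd X$, which is impossible.
\end{proof}

\subsection{Cancelling pairs}

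A \emph{cancelling pair} in a level system is one of the following:
\begin{itemize}
\item two annular members, joined by an incompressible annulus in $X_\Y$;
\item two sides of plates, which are the ends of a product $R\subset X$ whose vertical boundary lies in $X_\Y$.
\end{itemize}
The two sides may belong to the same plate, and other members may lie inside $R$.

\begin{lem}\label{lem:pair}
Let $\Y$ be a nonempty level system, and triangulate $X_\Y$ with size at most $c$. Then either some member has width bounded in terms of $K$ and $c$, or $\Y$ has a cancelling pair.
\end{lem}

\begin{proof}
We induct on the number of members, which is bounded. By Proposition \ref{prop:wide}, we may suppose some member $Y$ is loose in $X$. Either this gives a cancelling pair at once or, by Lemma \ref{lem:level}, $Y$ is removable in $X$ with far end a proper subsurface of a side of a plate $Y'$.

In the second case, delete $Y$ using Lemma \ref{lem:remove}. The far end can be read off from the pieces of $X_\Y$. A homeomorphism supported in it either acts trivially on the curve graph of $Y'$, or fixes a curve at bounded distance from the reference curve. So the width of $Y'$ changes by a bounded amount, and the other widths do not change. By induction, we may suppose the smaller system has a cancelling pair. Its annuli end on rims or on annular members. Since $Y$ can be isotoped into a collar of the interior of a side of $Y'$, these annuli can be isotoped off $Y$.
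\end{proof}

\subsection{The dual arc}

\begin{lem}\label{lem:dual}
Suppose a level system $\Y$ has a cancelling pair, and no member is removable in $E$. Then $\Y$ is essential in $X'$. Moreover, any collection of disjoint incompressible annuli in $X'_\Y$ with boundary on the members can be isotoped off $\alpha'$.
\end{lem}

\begin{proof}
If the pair consists of annuli, let $A$ be the annulus joining them. Otherwise put $R$ in the position of Lemma \ref{lem:level}(2), and let $A$ be a vertical annulus satisfying the hypotheses of Lemma \ref{lem:blocked}, if there is one.

\smallskip
\noindent\emph{Case 1. The annulus $A$ exists.}

Let $F\subset X'_\Y$ be a reducing sphere or a compressing disk for a side of a plate, chosen to meet $\alpha'$ as few times as possible. Once these have been excluded, let $F$ be the given annuli, isotoped to meet $\alpha'$ minimally. Put $m=|F\cap\alpha'|$. It suffices to show that $m=0$, since $E_\Y$ contains no such sphere or disk. So suppose $m>0$, discard the components that miss $\alpha'$, and let $Q=F\cap E$.

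By minimality, $Q$ is incompressible. It also has no boundary compression along $\Pi$. Indeed, one that joined two copies of $b'$ would lower $m$. One that joined a copy of $b'$ to itself would either give a compression, or show that a loop in $F$ is homotopic to a meridian of $K'$. But loops in $F$ are null-homologous.

Push $\bd F$ off the rims of the plates. Let $J$ be the link formed by the boundary curves of the plates, the cores of the annular members, and the curves of $\bd F$ that lie on sides of plates. Let $Z$ be its exterior in $E$. The components of $J$ are homotopically nontrivial in $X$, so $Z$ is irreducible. The surface $Q$ keeps the two properties above in $Z$, because a disk can be cut and pasted off the incompressible sides. We regard $A$ as joining two different components $c_1,c_2$ of $J$.

Shrink $P_1$ and $P_2$ slightly. They are incompressible in $Z$. Glue them by an orientation reversing homeomorphism that preserves the labels $b,m_1,m_2$ and matches up the $2|q|m$ arcs of $\bd Q$ in each. Call the resulting manifold $M$, and let $P$ be the image of the $P_i$. Then $M$ is irreducible. Its boundary consists of $\bd N(J)$, two tori containing $m_1$ and $m_2$, and a torus $T_0$ containing $b$. The filling $M(b)$ is the exterior of $J$ in $X$ with two meridional annuli identified, so it is also irreducible. In it, $P$ becomes an annulus $\widehat P$, which the core of the filling crosses once. The surface $Q$ becomes a surface $Q^*$ with
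\[ \chi(Q^*)=\chi(F)-m-2|q|m,\qquad |\bd Q^*\cap b|=4|q|m. \]
Since $Q$ is incompressible and has no boundary compression along $\Pi$, the loop theorem and an outermost arc argument with $P$ show that no essential arc of $Q^*$ is homotopic into $T_0$.

We check hypothesis (1) of Lemma \ref{lem:sutured}. For a suitable integer $n$, the class $z=[A\cap Z]-n[P]$ has zero boundary on $T_0$. In $M(b)$ it is represented by annuli. Suppose its norm is already zero in $M$, and represent it by incompressible annuli and tori missing $T_0$. They have an odd number of boundary curves around $c_1$ and $c_2$, and an even number around each other component of $J$. Linking number with $K$ and intersection number with $P$ give a map $H_1(M)\to\mathbb Z^2$ that vanishes on $\bd N(J)$ and is injective on the tori containing $m_1$ and $m_2$. So no annulus joins $J$ to those tori, and there is a chain of annuli from $c_1$ to $c_2$.

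The cores of these annuli are not homotopic to $m_i$, by linking number. They are not homotopic to $b$, which becomes trivial when $J$ and $T_0$ are filled, while $c_1$ does not. So the chain can be isotoped off $P$, into $Z$. For a pair of sides, this contradicts Lemma \ref{lem:blocked}. For a pair of annuli, follow the chain from $c_1$ until it first meets another member in an essential curve. Lemma \ref{lem:inE} then gives a removable member. Thus the norm of $z$ drops.

We check hypothesis (2). Let $T\subset M$ be an incompressible torus bounding a solid torus $U$ in $M(b)$. Then $U$ contains the core of the filling. Isotope $T$ to meet $P$ minimally. The curves of intersection are all parallel to $b$, or all parallel to the $m_i$. In the second case $\widehat P\cap U$ contains an incompressible annulus that the core crosses once. This is impossible, since such an annulus separates $U$. In the first case, $P$ cuts $T$ into annuli that cap off to spheres in $X$ meeting $\alpha$ twice. Each bounds a ball missing $J$. The subarc of $\alpha$ in this ball is unknotted, because $\alpha$ lies on an incompressible surface. Hence $T$ is parallel to $T_0$.

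Lemma \ref{lem:sutured} now gives $m+2|q|m-\chi(F)\geq4|q|m$, that is,
\[ -\chi(F)\geq(2|q|-1)\,m>0. \]
This contradicts $\chi(F)\geq0$.

\smallskip
\noindent\emph{Case 2. The annulus $A$ does not exist.}

By an isotopy near $S_0$, move the non-peripheral vertical annuli of $R$ off $\alpha$. If no peripheral vertical annulus meets $S_0$, then $R\subset E$. In that case the member inside $R$ nearest to an end is removable, or, if there is none, Lemma \ref{lem:inE} applies. So a peripheral vertical annulus meets $S_0$.

Two disjoint essential subsurfaces of $S$ of negative Euler characteristic cannot both have a boundary curve parallel to $\bd S$. So there is only one peripheral vertical annulus, and it meets each marked level at most once. Extend the ends of $R$ to $\bd X$ within their levels. Since $X$ has no essential annulus, $R$ extends to a product $R^+$ that reaches $\bd X$ and contains $\alpha$ in a single horizontal surface. No member lies inside $R^+$, because on either side of this surface the member nearest the end would be removable.

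Let $H\subset S^3$ be the union of $R^+$ and a slightly enlarged neighborhood of $K$. It is a copy of $R^+$, and its boundary consists of the two sides and some annuli. The knot $K$ is parallel in $H$ to the core $\gamma$ of one of these annuli. Let $\bd_0H$ be the union of that annulus and the two sides. Enlarge the crossing disk to $\alpha\times I$, so that $L\subset\bd_0H$ meets $\gamma$ twice. Twisting along this disk is a homeomorphism of $H$ taking $K$ to $K'$, and taking $\gamma$ to a curve $\gamma'$. The curves $\gamma$ and $\gamma'$ fill the essential four-holed sphere that is a neighborhood of $\gamma\cup L$.

Let $H'=H\cap X'$. It is irreducible, and contains an annulus $A'$ from $\gamma'$ to $\bd X'$. The surface $\bd_0H\rmv\gamma'$ is incompressible in $H$, as $\bd_0H\rmv\gamma$ is. Considering outermost arcs in $A'$, we find that $\bd_0H$ is incompressible in $H'$. We find in the same way that an incompressible annulus in $H'$ with boundary in $\bd_0H$ is either boundary parallel, or can be isotoped to have boundary disjoint from $\gamma'$.

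The part of $X'_\Y$ outside $H$ lies in $E_\Y$, and is glued to $H'$ along incompressible annuli that end on rims. It follows that $\Y$ is essential in $X'$. The given annuli can be isotoped to meet $H'$ in incompressible annuli whose boundaries miss $\gamma$. Those that are boundary parallel can be pushed off $\alpha'$. The boundaries of the others can be made disjoint from both $\gamma$ and $\gamma'$, and hence from $L$. These annuli then meet the crossing disk in circles. The circles are null-homotopic in $H$, so they are trivial in the annuli, and they can be removed because the punctured crossing disk is incompressible in $H'$. As the crossing disk contains $\alpha'$, we are done.
\end{proof}

\begin{prop}\label{prop:narrow}
Let $\Y$ be a nonempty level system, and triangulate $E_\Y$ with size at most $c$. Then some member is removable in $E$, or has width bounded in terms of $K$, $K'$, $q$ and $c$.
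\end{prop}

\begin{proof}
Suppose no member is removable in $E$. By Lemma \ref{lem:pair}, we may suppose there is a cancelling pair. By Lemma \ref{lem:dual}, $\Y$ is essential in $X'$.

Suppose a member is loose in $X'$. It determines an annulus to another member, or an $I$-bundle. Lemma \ref{lem:dual} moves that annulus, or the vertical boundary of that $I$-bundle, off $\alpha'$. The ends of $\alpha'$ lie on $\bd X'$, so the whole $I$-bundle then misses $\alpha'$. This contradicts Lemma \ref{lem:inE}. So no member is loose in $X'$, and Proposition \ref{prop:wide} applies there.
\end{proof}

\section{Classes of crossing changes}\label{sec:classes}

We now simplify a level system until it is empty, keeping the size of its exterior under control.

\begin{prop}\label{prop:bounded}
In the setting of Section \ref{sec:changes}, $E$ has a triangulation of size bounded in terms of $K$, $K'$ and $q$.
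\end{prop}

\begin{proof}
Begin with the system consisting of $S_{-1}$ and $S_1$, each with a collar of its boundary removed. There are finitely many choices for $S$, and finitely many arcs in $S$ up to homeomorphisms $h$ supported away from the collar. The map $h\times\mathrm{id}$, between the two members, extends by the identity over the rest of $X_\Y$. So $E_\Y$ has a triangulation of bounded size.

Given a nonempty system and a triangulation of bounded size, apply Proposition \ref{prop:narrow}. Delete a removable member using Lemma \ref{lem:remove}. Delete an annulus of bounded width by a Dehn filling along a slope of bounded length.

Suppose instead that a plate $Y$ has bounded width. Take a path $\gamma_0,\dots,\gamma_r$ of bounded length between its reference curves. Let $\Y_i$ consist of an annular neighborhood of $\gamma_i$ and the components of its complement in $Y$, with each pair of pants replaced by its three boundary annuli. A mapping class that fixes $\bd Y$ pointwise and preserves the oriented curve $\gamma_i$ is a product of classes supported in members of $\Y_i$. There are finitely many orbits of edges in the curve graph. So, after conjugating the $\gamma_i$ to standard curves, the gluing map of $Y$ factors as
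\[ h_0\,s_0\,h_1\,s_1\cdots s_r\,h_{r+1}, \]
where the $h_i$ lie in a computable finite set and $s_i$ is supported in $\Y_i$. Replace $Y$ by $\Y_0,\dots,\Y_r$, placed in this order on distinct levels inside $N(Y)$. The new exterior does not depend on the $s_i$, so it has a triangulation of bounded size.

Give a member of genus $g$ with $n$ boundary curves the weight $3g+n$. Each move replaces one member by boundedly many of smaller weight, so the multiset of weights decreases in a well-ordering. From a multiset and a size, we can compute finitely many possibilities for the next multiset, and a bound for the next size. This defines a computable, finitely branching tree with no infinite branch. The tree is finite, and the largest size occurring in it bounds the size for the empty system.
\end{proof}

It remains to bound the order.

\begin{lem}\label{lem:order}
In the setting of Section \ref{sec:changes}, $|q|\leq\max\{62,\,29+2\pi/\sigma\}$, where $\sigma$ is the length of the shortest closed geodesic in $X$ or $X'$.
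\end{lem}

\begin{proof}
Let $X_L$ be the exterior of $L$ in $X$. The meridians at the two ends of $\alpha$ do not commute in $\pi_1(X)$, since $\alpha$ is not homotopic into $\bd X$. So $L$ is homotopically nontrivial, $X_L$ is irreducible, and the punctured disk $D$ is incompressible. Suppose $T$ is an essential torus in $X_L$, meeting $D$ minimally.

If $T$ misses $D$, then it misses $\alpha$, so it is not parallel to $\bd X$. It does not bound a solid torus in $X$, as that would miss $D$. So it lies in a ball, and its curves of intersection with $S$ bound disks in $S\rmv\alpha$. We may therefore isotope $T$ off $S$. It then compresses in the complement of $S$, and hence in the complement of the crossing disk, a contradiction.

If $T$ meets $D$, then it does not lie in a ball. So it cuts off a solid torus or a collar of $\bd X$, which contains $L$. If the curves of $T\cap D$ are meridians of $K$, then the two meridians commute. If they are parallel to $L$, then $L$ is isotopic to $K$, or is a nontrivial cable with cabling slope $0$. All of these are impossible.

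So $X_L$ is atoroidal. It has a hyperbolic filling, so it is hyperbolic. The slopes giving $X$ and $X'$ are at distance $|q|$, so one has normalized length $\ell\geq\sqrt{|q|}$. If $\ell\geq7.823$, then the core of that filling is isotopic to a geodesic of length less than $2\pi/(\ell^2-28.78)$, by \cite{HK} and \cite[Corollary 6.13]{FPS}. The bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Reversing a change identifies the changes from $K$ to $K'$ with those from $K'$ to $K$, so assume $g(K')\leq g(K)$. By Lemmas \ref{lem:arc} and \ref{lem:order}, there are boundedly many possible orders. For each, Proposition \ref{prop:bounded} bounds the size of a triangulation of $E$ containing $b,m_1,m_2$ and $L$. These data, with an orientation, determine the pair $(K,L)$ up to equivalence. This proves finiteness.

For the algorithm, list all such triangulations up to the bound. Attach the $2$-handles along $b$ and $b'$. Keep the cases in which the results are the exteriors of $K$ and $K'$ with meridian $m_1$, and $L$ has linking number zero with $K$. The proof of Lemma \ref{lem:order} shows that the non-nugatory cases are exactly those in which $K\cup L$ is hyperbolic. Finally, compare these hyperbolic links to remove repetitions.
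\end{proof}

Corollary \ref{cor:gordian} follows by checking that the knots are distinct and that the list has an entry with $q=\pm1$. Corollary \ref{cor:cosmetic} follows by taking $K'=K$ and testing each entry for equivalence of oriented knots.

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:supply}]
By Culler and Shalen \cite{CS}, $V$ contains essential surfaces with two different boundary slopes, and we can find such a pair by search. A nontrivial peripheral loop acts without fixed points on the tree dual to one of them, so that surface cannot be homotoped off it.

Any other nontrivial loop is homotopic to a closed geodesic. This has a lift meeting a fixed ball in $\mathbb H^3$, and the pairs of endpoints of geodesics meeting the ball form a compact set. Cooper and Futer \cite{CF} show that any two planes in $\mathbb H^3$ at positive distance are separated by a lift of a closed immersed quasi-Fuchsian surface in $V$. So finitely many such lifts have limit circles that together separate all these pairs. A surface cannot be homotoped off a loop if one of its limit circles separates the ends of a lift of the loop.

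To find these surfaces, enumerate all maps of closed orientable surfaces into $V$, and their lifts. If a map is quasi-Fuchsian, the local-to-global principle for quasi-geodesics certifies this in finite time, with explicit constants. Its limit circle can then be computed to any precision, so one can verify that it separates two given small disks. Continue until the products of the separated pairs of disks cover the compact set.
\end{proof}

The last argument is Lackenby's \cite{La1}; see also \cite[Section 3]{La3} and \cite{BT}. We include it because our $M$ need not be atoroidal.

\begin{proof}[Proof of Lemma \ref{lem:sutured}]
By \cite{Ga,Sc}, there is a sequence of taut sutured manifold decompositions of $M$, along surfaces disjoint from $T_0$, which begins with a taut surface in the given class and ends with a manifold $M_n$ satisfying $H_2(M_n,\bd M_n\rmv T_0)=0$. Thus $M_n$ consists of balls and a component $W$ bounded by $T_0$ and a torus $T$. As in \cite[Section 3]{La3}, the sequence can be chosen so that $T$ carries sutures. They are essential, and there are at least two. The torus $T$ is incompressible, since $M$ is irreducible and has boundary on both sides of it.

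If $W(b)$ were taut, then tautness would pull back through the filled sequence \cite[Theorem 3.6]{Sc}, and the norm would not drop. Now $W(b)$ is irreducible, because $M(b)$ is. So $W(b)$ is a solid torus with meridional sutures. By hypothesis (2), $W$ is a collar of $T_0$, and the sutures have slope $b$.

Use $Q$ as a parameterizing surface. Its index is the number of its intersections with the sutures minus twice its Euler characteristic, so initially it is $-2\chi(Q)$. By \cite[Section 7]{Sc}, the index does not increase along the sequence, and each component of the final surface has nonnegative index. A component in $W$ contains at most one curve $\tau$ of $\bd Q\cap T_0$, since every arc in $W$ with ends on $T_0$ is homotopic into $T_0$. The rest of its boundary is homologous to $\tau$, and so meets the sutures at least $2\Delta(\tau,b)$ times. Summing over $\tau$ gives the inequality.
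\end{proof}

\end{document}
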